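# Acyclic affine models of conic bundles and irrational ℚ-homology threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Gurjar, Pradeep and Shastri, a smooth complex surface with the rational homology of a point is rational. We show that this fails in dimension three. In characteristic zero, every conic bundle $y^2-xz^2=f(x,t_1,\dots,t_m)$ is birational to a smooth affine variety whose motive is that of a point once $2$ is inverted, and so are certain bundles of Châtelet surfaces. In particular, every smooth complex cubic threefold is birational to a smooth affine threefold whose reduced integral homology is a finite $2$-group. The same holds for the Artin–Mumford threefold and for the stably rational, irrational threefolds of Beauville, Colliot-Thélène, Sansuc and Swinnerton-Dyer. Thus van de Ven's rationality question, posed with rational coefficients or modulo an odd prime, has a negative answer in the smallest possible dimension. We do not decide the question for contractible threefolds.

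## 1. Introduction

### 1.1. Context and motivation

A smooth complex variety is *acyclic* with respect to a ring $R$ if its reduced singular homology with coefficients in $R$ vanishes. In dimension two this condition determines the birational type. Gurjar and Shastri proved that $\mathbb Z$-acyclic surfaces are rational [GS]. The rationality of $\mathbb Q$-acyclic surfaces was established by Gurjar, Pradeep and Shastri [PS, GPS, GP]. The generalized van de Ven question asks whether contractible smooth varieties of any dimension are rational; see [Za, §7.2] and [AØ, Question 8].

In dimension three the known results point towards rationality. Kaliman and Saveliev proved it for contractible affine threefolds with a nontrivial action of the additive group [KS]. Liu and Roy proved it for all Koras–Russell threefolds, and showed that the Artin–Mumford threefold has no contractible affine open subset [LR]. To our knowledge, it was not known whether the theorem of Gurjar, Pradeep and Shastri extends to dimension three, that is, whether every $\mathbb Q$-acyclic smooth affine threefold is rational.

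We answer this question negatively. Let $k$ be a field of characteristic zero and put $K=k(t_1,\dots,t_m)$. We consider the $k$-varieties of dimension $m+2$ defined birationally by

$$y^2-xz^2=f(x),\qquad f\in K(x)^\times, \tag{I}$$

or by

$$y^2-az^2=f(x),\qquad a\in K^\times,\quad f\in K[x]\ \text{of odd degree}. \tag{II}$$

Our main result, Theorem 4.1.1, states that *each of them is birational to a smooth affine $k$-variety $X$ with*

$$M(X)\simeq \mathbb Z[1/2]\quad\text{in } \mathrm{DM}(k,\mathbb Z[1/2]).$$

Over $\mathbb C$, the reduced integral homology of $X$ is then a finite $2$-group. In Section 4.2 we deduce that a smooth affine threefold with this property can be

- birational to any prescribed smooth cubic threefold, hence irrational;
- unirational but not stably rational;
- stably rational but not rational.

Smooth cubic hypersurfaces of higher dimension have such models as well.

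The proof has two steps. In Section 3 we find acyclic models of (I) and (II) as surfaces over $K$. The singular fibres of the conic bundle carry its birational complexity. We replace them by double fibres that are forms of $\mathbf G_m$, and these do not contribute to the motive once $2$ is inverted. Over $\mathbb C$, the resulting surfaces are $\mathbb Q$-homology planes fibred in punctured lines, of the kind studied by Fujita [Fu] and by Miyanishi and Sugie [MS]. Real forms of such surfaces were studied by Dubouloz and Mangolte [DM], and the motives of complex acyclic surfaces were computed by Asok [As]. What matters here is that the Galois group permutes the double fibres, so the surfaces need not be rational over $K$.

In Section 2 we pass from $K$ down to $k$, one variable at a time. An acyclic variety over $k(t)$ spreads out over an open subset of the line, and we fill in the missing fibres with affine spaces by rescaling around a rational point. This operation is a dilatation in the sense of [BLR, §3.2]. Its use for producing acyclic varieties goes back to Kaliman [Ka]; see also [KZ].

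**Remark 1.1.1.** Our examples have $2$-torsion in their homology, and for the varieties (I) in general this cannot be avoided (Proposition 4.3.1). We therefore do not settle van de Ven's original question for contractible threefolds. Our results do show that a positive answer cannot be deduced from acyclicity over $\mathbb Z[1/2]$, even at the level of motives.

### 1.2. The motivic formalism

Throughout, fields have characteristic zero and $\Lambda=\mathbb Z[1/2]$. We write $\mathrm{DM}(S,\Lambda)$ for the triangulated category of motives over $S$, and $M_S(X)$ for the motive of a smooth $S$-scheme $X$. The base $S$ is always a field or an open subset of the affine line over a field. Over a field we omit the subscript.

We use the following standard facts. See [CD1] and [CD2, §§2, 5] for (M1)–(M3), and [MVW] for the others.

**(M1)** The motive $M_S(X)$ commutes with base change. Over a field, $M(X\times Y)=M(X)\otimes M(Y)$ and $M(\mathbf A^n)=\Lambda$. For $p:\mathbf A^1_k\to\operatorname{Spec}k$ there is a functor $p_\sharp$ with $p_\sharp M_{\mathbf A^1}(X)=M(X)$, naturally in $X$.

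**(M2)** *Localization.* An object of $\mathrm{DM}(\mathbf A^1_k,\Lambda)$ is zero if its restrictions to a nonempty open subset and to the complementary closed points are zero.

**(M3)** *Continuity.* A constructible object over an open subset of $\mathbf A^1_k$ that vanishes at the generic point vanishes on a nonempty open subset.

**(M4)** *Transfers.* Let a finite $2$-group $G$ act on a smooth affine scheme $W$ over a field. Assume that the action is free on a dense open subset and that $W/G$ is smooth. Then $\pi:W\to W/G$ maps the image of the idempotent $|G|^{-1}\sum_{g\in G} g$ on $M(W)$ isomorphically onto $M(W/G)$. Indeed, the transposed graph satisfies $\pi\circ{}^t\pi=|G|$ and ${}^t\pi\circ\pi=\sum_g g$. In particular, $\Lambda$ is a summand of the motive of a quadratic field extension, so base change to such an extension is conservative.

**(M5)** *Weight one.* For $Z$ closed in a smooth scheme $W$, let $M_Z(W)$ be the cone of $M(W-Z)\to M(W)$. Naturally in the pair,
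$$\operatorname{Hom}(M_Z(W),\Lambda(1)[i])=H^{i-1}_Z(W,\mathbf G_m)\otimes\Lambda .$$
We have $M(\mathbf G_m)=\Lambda\oplus\Lambda(1)[1]$. A unit $u:W\to\mathbf G_m$ induces the map whose components are the structure map and $u\otimes1\in\mathcal O(W)^\times\otimes\Lambda$. Moreover, $\operatorname{End}(\Lambda(1)[2])=\Lambda$.

**(M6)** *Purity.* If $Z$ is a smooth divisor in $W$, then $M_Z(W)\simeq M(Z)(1)[2]$.

**(M7)** For an odd prime $\ell$, étale cohomology with coefficients in $\mathbb F_\ell$ factors through $\mathrm{DM}(\mathbb C,\Lambda)$.

## 2. Acyclic models over the affine line

### 2.1. Motivically acyclic schemes

**Definition 2.1.1.** A smooth $S$-scheme $X$ of finite type is *motivically acyclic over $S$* if the structure map $M_S(X)\to\Lambda_S$ is an isomorphism.

Over a field, such a scheme is geometrically connected, hence integral.

**Lemma 2.1.2.** *If $X$ is motivically acyclic over $\mathbb C$, then $\widetilde H_*(X(\mathbb C),\mathbb Z)$ is a finite $2$-group.*

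*Proof.* By (M7) and the comparison theorem, $\widetilde H^*(X(\mathbb C),\mathbb F_\ell)=0$ for all odd primes $\ell$. The integral homology is finitely generated, so the universal coefficient theorem gives the claim. ∎

Motivic acyclicity can be tested on fibres; compare [DDØ, §2.2] for the corresponding statement in stable motivic homotopy theory. We need the following form of this principle.

**Lemma 2.1.3.** *Let $X\to\mathbf A^1_k$ be smooth and of finite type. Assume that $X$ is motivically acyclic over a nonempty open subset $U\subset\mathbf A^1_k$, and that the fibres over the points outside $U$ are affine spaces. Then $X$ is motivically acyclic over $k$.*

*Proof.* By (M1) and (M2), the cone of $M_{\mathbf A^1}(X)\to\Lambda_{\mathbf A^1}$ is zero. Applying $p_\sharp$ gives $M(X)\simeq M(\mathbf A^1)\simeq\Lambda$. ∎

### 2.2. Dilatation along a section

**Theorem 2.2.1.** *Let $V$ be a smooth affine variety over $k(t)$ that is motivically acyclic and has a rational point. Then $V$ is the generic fibre of a smooth morphism $X\to\mathbf A^1_k$, where $X$ is a smooth affine $k$-variety that is motivically acyclic and has a rational point.*

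*Proof.* Put $n=\dim V$. Embed $V$ in $\mathbf A^N_{k(t)}$ so that the rational point is the origin and the tangent space there is $\{x_{n+1}=\dots=x_N=0\}$. For each $j>n$, the ideal of $V$ contains a polynomial
$$F_j=x_j+\sum_{d\ge2}F_{j,d},$$
with $F_{j,d}$ homogeneous of degree $d$.

Let $\mathcal V$ be the closure of $V$ in $\mathbf A^N_{k[t]}$. It is smooth over a nonempty open subset of the line. By (M3), it is motivically acyclic over a smaller one. We can therefore choose $0\ne g\in k[t]$ such that

1. $\mathcal V$ is smooth and motivically acyclic over $U=\{g\neq0\}$;
2. all the polynomials $gF_j$ have coefficients in $k[t]$.

Let $X\subset\mathbf A^N_{k[t]}$ be the reduced closure of the rescaled variety
$$\{\mathbf x\in\mathbf A^N_{k(t)}: g^2\mathbf x\in V\}.$$
Then $X$ is affine and integral of dimension $n+1$, and it contains the zero section. Multiplication by $g^2$ identifies $X|_U$ with $\mathcal V|_U$.

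It remains to determine the fibre $X_c$ over a closed point $c$ with $g(c)=0$. The polynomials
$$F'_j(\mathbf x)=g^{-2}F_j(g^2\mathbf x)=x_j+\sum_{d\ge2}g^{2d-3}\,(gF_{j,d})(\mathbf x)$$
have coefficients in $k[t]$, vanish on $X$, and satisfy $F'_j\equiv x_j \pmod g$. Let $X'\supset X$ be the closed subscheme they define. Its fibre $X'_c$ is the linear subspace $\mathbf A^n_{\kappa(c)}$. Along this fibre the matrix $(\partial F'_j/\partial x_i)_{i,j>n}$ is the identity. Hence $X'\to\mathbf A^1_k$ is smooth of relative dimension $n$ along $X'_c$.

The fibre $X_c$ is nonempty, since it meets the zero section, and it is cut out in $X$ by one equation. So it has dimension $n$, and therefore $X_c=X'_c$ as sets. At a closed point $w$ of this fibre, the map $\mathcal O_{X',w}\to\mathcal O_{X,w}$ is a surjection of local rings of dimension $n+1$ whose source is regular. It is thus an isomorphism.

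It follows that $X\to\mathbf A^1_k$ is smooth and that $X_c\simeq\mathbf A^n_{\kappa(c)}$. Lemma 2.1.3 shows that $X$ is motivically acyclic. The zero section provides a $k$-point. ∎

**Corollary 2.2.2.** *Let $V$ be a smooth affine variety over $K=k(t_1,\dots,t_m)$ that is motivically acyclic and has a rational point. Then there is a motivically acyclic smooth affine $k$-variety $X$ whose function field is $k$-isomorphic to $K(V)$.*

*Proof.* Apply Theorem 2.2.1 successively over the fields $k(t_1,\dots,t_i)$ for $i=m-1,\dots,0$. ∎

## 3. Homology planes over non-closed fields

In this section $K$ is any field of characteristic zero, and $P\in K[x]$ is a squarefree polynomial with $P(0)\ne0$.

### 3.1. Signs act trivially

**Lemma 3.1.1.**

1. *The map $q\mapsto\pm q^d$ acts on $M(\mathbf G_m)=\Lambda\oplus\Lambda(1)[1]$ as $\operatorname{diag}(1,d)$.*
2. *If $\mathbf G_m$ acts on a smooth $K$-scheme $W$, then $-1\in\mathbf G_m(K)$ acts on $M(W)$ as the identity.*

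*Proof.* The element $-1$ is trivial in $K^\times\otimes\Lambda$, so (M5) gives the first assertion. For the same reason, the points $1$ and $-1$ induce the same map $\Lambda\to M(\mathbf G_m)$. Tensoring with $M(W)$ and composing with the action gives the second. ∎

### 3.2. Conic bundles split by a square root of the coordinate

**3.2.1.** Let $W\subset\mathbf A^4_K$ be the surface with coordinates $(r,\eta,\zeta,s)$ and equations
$$r^2\eta^2-\zeta^2=1,\qquad s^2=P(r^2).$$

The first equation defines a surface that is smooth over the $r$-line, since $r\eta$ and $\zeta$ have no common zero on it. The second defines a smooth curve, since $P(r^2)$ is squarefree. Their fibre product $W$ over the $r$-line is therefore smooth.

The group $G=(\mathbb Z/2)^2$ acts on $W$ through
$$\sigma_1(r,\eta,\zeta,s)=(-r,-\eta,-\zeta,s),\qquad \sigma_2(r,\eta,\zeta,s)=(r,-\eta,-\zeta,-s).$$
A fixed point of $\sigma_1$ or $\sigma_2$ would have $\eta=\zeta=0$, contradicting the first equation. A fixed point of $\sigma_1\sigma_2$ would have $r=s=0$, contradicting $P(0)\ne0$. So the action is free, and
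$$V_P=W/G$$
is a smooth affine surface over $K$.

**Theorem 3.2.2.** *The surface $V_P$ is motivically acyclic, has a rational point, and is birational over $K$ to $y^2-xz^2=P(x)$.*

*Proof.* *The birational type.* The functions
$$x=r^2,\qquad y=sr\eta,\qquad z=s\zeta/r$$
are $G$-invariant and satisfy $y^2-xz^2=P(x)$. Over the open set $xP(x)\neq0$, a point of $W$ above $(x,y,z)$ is the same as a choice of square roots $r$ of $x$ and $s$ of $P(x)$. The group $G$ permutes these choices simply transitively. Hence $V_P$ and the surface $y^2-xz^2=P(x)$ are isomorphic over $xP(x)\ne0$.

*The fibre over $x=0$.* The divisor of $r$ on $W$ is reduced. In terms of the invariant function $\beta=\eta\zeta$, it is
$$\mathbf A^1_\beta\times\operatorname{Spec}K[\zeta,s]/(\zeta^2+1,\ s^2-P(0)).$$
The second factor is a $G$-torsor over $K$. So the image of this divisor in $V_P$ is a curve $L\simeq\mathbf A^1_K$. In particular, $V_P$ has a rational point. Since $W\to V_P$ is étale and $x=r^2$, we have
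$$\operatorname{div}(x)=2L. \tag{3.2.2.1}$$

*The complement of $L$.* Put $V^\circ=V_P-L$ and $W^\circ=W\cap\{r\ne0\}$. Let $C$ be the curve $\{s^2=P(r^2),\ r\ne0\}$. The function $q=r\eta+\zeta$ is a unit with inverse $r\eta-\zeta$, and it gives an isomorphism $W^\circ\simeq\mathbf G_m\times C$. In these coordinates,
$$\sigma_1(q,r,s)=(q^{-1},-r,s),\qquad \sigma_2(q,r,s)=(-q,r,-s).$$
Put $e_i=(1+\sigma_i)/2$. By (M4), the motive $M(V^\circ)$ is the image of $e_1e_2$ on $M(W^\circ)=M(\mathbf G_m)\otimes M(C)$.

By Lemma 3.1.1, the involution $\sigma_2$ acts trivially on the first factor. On the second it acts by the covering involution of $r:C\to\mathbf G_m$. By (M4), the morphism $(q,r)$ therefore maps the image of $e_2$ isomorphically onto $M(\mathbf G_m)\otimes M(\mathbf G_m)$.

This identification is equivariant for $\sigma_1$, which acts on the target as $\operatorname{diag}(1,-1)\otimes\mathrm{id}$ by Lemma 3.1.1. Hence $r$ maps the image of $e_1e_2$ isomorphically onto $M(\mathbf G_m)$. Finally, $r\mapsto r^2$ acts on $M(\mathbf G_m)$ as $\operatorname{diag}(1,2)$, which is invertible. We conclude that
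$$x_*:M(V^\circ)\longrightarrow M(\mathbf G_m)$$
is an isomorphism.

*Gluing.* The function $x$ induces a morphism of distinguished triangles
$$\begin{array}{ccccc}
M(V^\circ)&\longrightarrow&M(V_P)&\longrightarrow&M_L(V_P)\\
\downarrow&&\downarrow&&\downarrow\\
M(\mathbf G_m)&\longrightarrow&M(\mathbf A^1)&\longrightarrow&M_{\{0\}}(\mathbf A^1).
\end{array}$$
By (M6), both objects on the right are isomorphic to $\Lambda(1)[2]$. By (M5), their groups of maps to $\Lambda(1)[2]$ are free $\Lambda$-modules generated by the divisor classes $[L]$ and $[0]$. These two classes are therefore isomorphisms.

By (3.2.2.1), the composite of the right vertical map with $[0]$ is $2[L]$. So the right vertical map is an isomorphism. The left one is an isomorphism by the previous step. Hence $M(V_P)\simeq M(\mathbf A^1)\simeq\Lambda$. ∎

**Example 3.2.3.** Take $K=\mathbb R$ and $P=(x+1)(x+2)(x+3)$. Choose a smooth projective model of $V_P$ on which $x$ is a morphism. Its real locus maps onto the disconnected subset $[-3,-2]\cup[-1,+\infty]$ of $\mathbf P^1(\mathbb R)$. Thus $V_P$ is not rational over $\mathbb R$, although it is motivically acyclic and has a rational point.

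### 3.3. Châtelet surfaces

**3.3.1.** Let $a\in K^\times$, and let $W'\subset\mathbf A^3_K$ be the surface
$$s^2=P(u^2-av^2).$$
Since $P$ is squarefree, a singular point would have $u=v=s=0$. The origin does not lie on $W'$, because $P(0)\ne0$. So $W'$ is smooth, and the involution $\iota(u,v,s)=(-u,-v,-s)$ acts freely on it. We put
$$V_{a,P}=W'/\iota .$$

**Theorem 3.3.2.** *The smooth affine surface $V_{a,P}$ is motivically acyclic, has a rational point, and is birational over $K$ to $y^2-az^2=xP(x)$.*

*Proof.* The invariant functions $x=u^2-av^2$, $y=su$ and $z=sv$ satisfy $y^2-az^2=xP(x)$. Over $P(x)\ne0$, a point of $W'$ above $(x,y,z)$ is the same as a square root $s$ of $P(x)$. This gives the birational type. The orbit $\{u=v=0,\ s^2=P(0)\}$ defines a rational point.

To prove acyclicity we may assume, by (M4), that $a$ is a square. Then $W'$ has equation $s^2=P(\xi\eta)$, where $\xi,\eta=u\pm\sqrt a\,v$. The group $\mathbf G_m$ acts on it by
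$$\lambda\cdot(\xi,\eta,s)=(\lambda\xi,\lambda^{-1}\eta,s).$$
The involution $\iota$ is the composite of $-1\in\mathbf G_m$ with $\tau(\xi,\eta,s)=(\xi,\eta,-s)$. By Lemma 3.1.1, the involutions $\iota$ and $\tau$ induce the same endomorphism of $M(W')$. Applying (M4) to both gives
$$M(V_{a,P})\simeq M(W'/\tau)=M(\mathbf A^2)\simeq\Lambda,$$
compatibly with the structure maps. ∎

## 4. Acyclic models of conic bundles

### 4.1. The main theorem

**Theorem 4.1.1.** *Let $k$ be a field of characteristic zero and $K=k(t_1,\dots,t_m)$. Every $k$-variety defined birationally by an equation (I) or (II) is birational to a smooth affine $k$-variety $X$ with $M(X)\simeq\mathbb Z[1/2]$. If $k=\mathbb C$, then $\widetilde H_*(X(\mathbb C),\mathbb Z)$ is a finite $2$-group.*

*Proof.* Multiplying $f$ by a square in $K(x)^\times$ does not change the birational type, so we may assume that $f$ is a squarefree polynomial.

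In case (I), either $f=P$ or $f=xP$, with $P$ squarefree and $P(0)\ne0$. In the second case, the substitution $(y,z)\mapsto(xz,y)$ turns the equation into $y^2-xz^2=-P$. Theorem 3.2.2 thus gives a motivically acyclic smooth affine model over $K$ with a rational point.

In case (II), the degree $d$ of $f$ is still odd. Put $P(x)=x^df(1/x)$. This polynomial is squarefree, and $P(0)\neq0$. Since $f(1/x)=x^{-(d+1)}\,xP(x)$ and $d+1$ is even, the surface is birational to $y^2-az^2=xP(x)$. Theorem 3.3.2 gives a model with the same properties.

In both cases we conclude by Corollary 2.2.2 and Lemma 2.1.2. ∎

The following criterion is convenient for recognizing the varieties (I).

**Corollary 4.1.2.** *Let $Y$ be a complex variety with an equation*
$$Ay^2+2Byz+Cz^2+2Dy+2Ez+F=0$$
*in a projective or weighted projective space, where $A,\dots,F$ are forms in variables $w_0,\dots,w_n$ of weight one. Assume that $\delta=B^2-AC$ is a quadratic form of rank at least two. Then $Y$ is birational to a motivically acyclic smooth affine variety.*

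*Proof.* After a linear change of the $w_i$, we have $\delta=w_0w_1+\delta'(w_2,\dots,w_n)$. In the chart $w_0=1$, the functions $x=\delta,w_2,\dots,w_n$ are coordinates on $\mathbf A^n$. The generic fibre of $Y$ over $\mathbf A^n$ is an affine conic whose quadratic part is nondegenerate of discriminant $x$.

A translation removes the linear terms, and the quadratic part is equivalent to a multiple of $y^2-xz^2$. So $Y$ is birational to $y^2-xz^2=f$ for some $f\in\mathbb C(x,w_2,\dots,w_n)$. If $f\ne0$, Theorem 4.1.1 applies. If $f=0$, then $x=(y/z)^2$ and $Y$ is birational to an affine space. ∎

### 4.2. Irrational examples

**4.2.1. Example 1: Cubic hypersurfaces.**

**Proposition 4.2.2.** *Every smooth complex cubic hypersurface of dimension at least two is birational to a motivically acyclic smooth affine variety.*

*Proof.* Such a cubic $Y$ contains a line, which we take to be $\{w_0=\dots=w_n=0\}$, with coordinates $(y:z)$. Then $Y$ has an equation as in Corollary 4.1.2, with $A,B,C$ linear.

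Suppose that $\delta$ has rank at most one, so that it is a square in $\mathbb C[w]$. Then $Q=Ay^2+2Byz+Cz^2$ is either zero or a product of two factors linear in $(y,z)$ over $\mathbb C(w)$. By Gauss's lemma, the factors can be chosen with coefficients in $\mathbb C[w]$. Since $Q$ is linear in $w$, one of them has constant coefficients.

Hence there is a point $(y_0:z_0)$ of the line at which the linear form $Q(y_0,z_0)$ in $w$ vanishes identically. This linear form is the differential of the equation at that point, so $Y$ is singular there. This contradiction shows that $\delta$ has rank at least two, and Corollary 4.1.2 applies. ∎

Smooth cubic threefolds are irrational by Clemens and Griffiths [CG]. As an explicit case, the Fermat cubic threefold can be written as
$$w_0y^2+w_1z^2=w_0^3+w_1^3+w_2^3.$$
Putting $(w_0,w_1,w_2)=(1,-x,t)$ gives $y^2-xz^2=1+t^3-x^3$. The corresponding acyclic threefold is fibred over the $t$-line, with generic fibre
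$$\{r^2\eta^2-\zeta^2=1,\ \ s^2=1+t^3-r^6\}/(\mathbb Z/2)^2 .$$

**4.2.3. Example 2: Nodal quartic double solids.** Consider a double cover of $\mathbf P^3$ branched along a quartic surface with a node. Placing the node at $(z:w)=(1:0:0:0)$, we obtain an equation
$$y^2=Q_2(w)z^2+2Q_3(w)z+Q_4(w),$$
where $Q_2$ has rank three. Corollary 4.1.2 applies with $\delta=Q_2$.

The Artin–Mumford threefold is a resolution of such a double solid. It is unirational and its Brauer group contains an element of order two, so it is not stably rational [AM].

**4.2.4. Example 3: Stably rational threefolds.** Beauville, Colliot-Thélène, Sansuc and Swinnerton-Dyer constructed complex threefolds that are stably rational but not rational [BCSS]. They have equations $y^2-a(t)z^2=f(x,t)$ with $f$ cubic in $x$, so they are of type (II).

Combining these examples, we obtain the following.

**Theorem 4.2.5.** *Among the smooth affine complex threefolds whose reduced integral homology is a finite $2$-group, there are*

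1. *threefolds birational to any given smooth cubic threefold;*
2. *unirational threefolds that are not stably rational;*
3. *stably rational threefolds that are not rational.*

*Moreover, a $\mathbb Q$-acyclic smooth affine complex variety of dimension $n$ that is not rational exists if and only if $n\ge3$.*

*Proof.* The three assertions follow from Examples 1–3, Theorem 4.1.1 and Lemma 2.1.2.

For $n\ge3$, take the product of a threefold as in (2) with $\mathbf A^{n-3}$. The only $\mathbb Q$-acyclic smooth curve is $\mathbf A^1$, and $\mathbb Q$-acyclic smooth surfaces are rational [PS, GPS, GP]. ∎

### 4.3. The prime two

The coefficient ring in Theorem 4.1.1 is optimal. This follows from the Brauer group obstruction, which was used in the same way in [LR].

**Proposition 4.3.1.** *If a smooth complex variety $X$ is birational to the Artin–Mumford threefold, then $H^2(X(\mathbb C),\mathbb F_2)\ne0$.*

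*Proof.* Let $\overline X$ be a smooth compactification of $X$. The Brauer group is a birational invariant of smooth proper varieties, so $\operatorname{Br}(\overline X)$ contains an element of order two. The restriction $\operatorname{Br}(\overline X)\to\operatorname{Br}(X)$ is injective. By the Kummer sequence, $H^2_{\text{ét}}(X,\mu_2)$ surjects onto $\operatorname{Br}(X)[2]$, and is therefore nonzero. ∎
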